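# The Boltzmann–Nordheim equation from many-body Bose dynamics on the kinetic time scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the nonlinear Boltzmann–Nordheim equation from the Schrödinger dynamics of a weakly interacting Bose gas in dimension $d\ge3$. The initial state is quasifree and need not be near equilibrium. The result holds up to time $\tau_0\lambda^{-2}$, where $\lambda$ is the coupling and $\tau_0>0$ is fixed. Persistence of quasifreeness is part of the conclusion. The two-body interaction has a momentum cutoff and no forward scattering.

## 1. Introduction

### 1.1 Previous results

Start a quantum gas of density of order one and coupling $\lambda\ll1$ in a homogeneous quasifree state. Its momentum distribution at time $\tau\lambda^{-2}$ is conjectured to converge to a solution of the kinetic equation of Nordheim and Uehling–Uhlenbeck [1]. The best previous results are the following.

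- Hugenholtz, Ho–Landau, Benedetto–Castella–Esposito–Pulvirenti and Lukkarinen–Spohn [2] analysed terms of the perturbation series, without controlling the remainder.
- Erdős–Salmhofer–Yau [3] obtained the equation assuming that restricted quasifreeness persists. X. Chen–Holmer [4] obtained a quadratic Boltzmann equation assuming uniform regularity bounds on the many-body solution.
- T. Chen–Hott [5] proved unconditional results near a condensate of density $n_c\gg1$. Their collision term is a correction of order $1/n_c$, controlled for times of order $(\log n_c)^2$, so its total effect tends to zero. Cárdenas–Chen [6] proved a related result for fermions.
- Madsen–Nam–Spohn–Tran [7] reached the kinetic time for the *equilibrium* time correlation of a lattice Fermi gas in $d\ge4$. They record the nonequilibrium problem as open; see also [8].
- For *classical* waves, the analogous problem was solved by Deng–Hani [9].

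To my knowledge, Theorem 1 is the first unconditional derivation of the Boltzmann–Nordheim equation from Hamiltonian many-body dynamics over times in which collisions change the distribution by order one.

### 1.2 The theorem

Let $d\ge3$ and $\Lambda=L^{-1}\mathbb Z^d$. On the bosonic Fock space over the torus of side $2\pi L$, with $[a_k,a_p^*]=\delta_{kp}$ and $n_k=a_k^*a_k$, let
$$
H=H_0+\lambda V,\qquad H_0=\sum_{k\in\Lambda}|k|^2n_k,\qquad
V=\frac1{2L^d}\sum_{k_1+k_2=k_3+k_4}W(k_1,k_2,k_3,k_4)\,a_{k_1}^*a_{k_2}^*a_{k_3}a_{k_4}.
$$
Fix a real, smooth, compactly supported function $W_0$ on $\{k_1+k_2=k_3+k_4\}$, invariant under $k_1\leftrightarrow k_2$ and under $(k_1,k_2)\leftrightarrow(k_3,k_4)$. We treat two cases.

- **(A)** $W_0$ vanishes when $k_1=k_3$, and $W=W_0$. We put $\kappa=0$ and $\eta=1$.
- **(B)** $W_0$ is arbitrary, and $W=W_0\,\chi\big(\frac{k_1-k_3}\eta\big)\chi\big(\frac{k_1-k_4}\eta\big)$. Here $\chi(x)=1-e^{-|x|^2}$ and $\eta=\lambda^\kappa$, with $0<\kappa<1$.

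Let $B$ be a closed ball with $\operatorname{supp}W_0\subset B^4$, and let $f_0\ge0$ be a Schwartz function that is positive on $B$. Put
$$
\rho_0=\bigotimes_{k\in\Lambda}\frac1{1+f_0(k)}\Big(\frac{f_0(k)}{1+f_0(k)}\Big)^{n_k},\qquad \rho_t=e^{-itH}\rho_0e^{itH}.
$$
With $f_j=f(k_j)$, write
$$
\Omega=|k_1|^2+|k_2|^2-|k_3|^2-|k_4|^2,\qquad
\mathcal G(f)=(1+f_1)(1+f_2)f_3f_4-f_1f_2(1+f_3)(1+f_4).
$$
The Boltzmann–Nordheim equation is
$$
\partial_\tau f=Q(f),\quad f(0)=f_0,\qquad Q(f)(k_1)=4\pi\int W_0^2\,\delta(\Omega)\,\mathcal G(f)\,dk_3\,dk_4. \tag{1}
$$
In the coordinates
$$
(k_1,k_2,k_3,k_4)=(k,\,k+p+q,\,k+p,\,k+q) \tag{2}
$$
we have $\Omega=2p\cdot q$, and the measure $\delta(2p\cdot q)\,dp\,dq$ is locally finite. Thus $Q$ is a bounded cubic polynomial on $C_b(\mathbb R^d)$, and (1) has a unique local solution.

**Theorem 1.** *There are $\tau_0>0$, depending only on $d,W_0,f_0$, and $\epsilon,C>0$, depending also on $\kappa$, such that the following holds for small $\lambda$ and $\lambda^{-2}\le L\le\exp(\lambda^{-\epsilon})$.*

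*(i) The momentum distribution follows (1):*
$$
\sup_{0\le\tau\le\tau_0}\ \sup_{k\in\Lambda}\big|\operatorname{tr}(n_k\rho_{\tau/\lambda^2})-f(\tau,k)\big|\le
\begin{cases}C\lambda|\log\lambda|^C&\text{in case (A)},\\ C\lambda^{1-\kappa}|\log\lambda|^C+C\lambda^{(d-1)\kappa}&\text{in case (B)}.\end{cases}
$$

*(ii) Quasifreeness persists. Let $\phi\in C_c(\mathbb R^d)$, $a(\phi)=L^{-d/2}\sum_k\overline{\phi(k)}a_k$ and $\tau\in[0,\tau_0]$. As $\lambda\to0$,*
$$
\operatorname{tr}\big(e^{i(a(\phi)+a(\phi)^*)}\rho_{\tau/\lambda^2}\big)\longrightarrow\exp\Big(-\int\big(f(\tau,k)+\tfrac12\big)|\phi(k)|^2\,dk\Big).
$$

**Scope.** As in Lanford's theorem, $\tau_0$ is a small constant. Case (B) includes
$$
W_0=\tfrac12\big(\hat v(k_1-k_3)+\hat v(k_1-k_4)\big)\prod_j\varphi(k_j)
$$
for any real even Schwartz potential $v$ and real $\varphi\in C_c^\infty$. The forward cutoff disappears in the limit, while $\varphi$ remains. The theorem does not cover local potentials without these cutoffs, fermions, or the condensate setting of [5].

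### 1.3 Method

The remainder of the Dyson series is an expectation of a high-degree polynomial in the unknown state $\rho_t$. We avoid estimating it. Instead we construct a mixture of coherent states whose centres are explicit polynomials in a Gaussian field, and which solves the von Neumann equation to order $C\log L$ in $\lambda$. Coherent-state symbols of bounded operators have bounded derivatives, and the quantum evolution preserves operator norms. The trace-norm error is therefore controlled by Gaussian moments alone (Section 4).

Those moments, and the Dyson coefficients, are estimated by one diagram bound (Section 3).

The coherent-state representation is due to Glauber and Sudarshan [10]. Trace-norm approximation by Gaussian mixtures was used for open systems in [11]. The strategy of Section 3 (remove the leading subgraphs, run a counting algorithm, treat ladders separately) is that of Deng–Hani [9]. The absence of forward scattering allows a short independent proof.

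## 2. Elementary estimates

In Sections 2 and 3, let $3\le T\le L$, $0\le t\le T$ and $0<\eta\le1$. Constants $C$ are independent of $T,L,\eta$ and of the order of expansion. We use two properties of $W$.

- **(W1)** $|W|\le C\eta^{-1}\min(|k_1-k_3|,|k_1-k_4|)$.
- **(W2)** $W$ is $W_0$ times a superposition of plane waves in $(k_1-k_3,k_1-k_4)$, with total mass at most $4$ and first moment at most $C/\eta$.

Let $\mathcal A$ be the Banach algebra of functions $\phi(k)=\int e^{ik\cdot y}d\mu(y)$, with norm $\|\phi\|=\int d|\mu|$. Let $\mathcal A_1$ be the subalgebra with norm $\int(1+|y|)\,d|\mu|$.

A *vertex* has four numbered slots carrying momenta in $\Lambda$, with $k_1+k_2=k_3+k_4$. Slots 1 and 2 are outgoing, and slots 3 and 4 are incoming. An *edge* joins an outgoing slot to an incoming slot and identifies their momenta. We write $W_v,\Omega_v$ for the values of $W,\Omega$ at $v$.

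**Lemma 2.** *Let $I$ be an interval of length $1/T$. If two momenta at a vertex are fixed and the others summed, then $L^{-d}\sum|W|1_{\Omega\in I}\le C/(\eta T)$. If only one is fixed, then $L^{-2d}\sum|W|1_{\Omega\in I}\le C/T$.*

*Proof.* All momenta are bounded and $L\ge T$. So each normalized lattice count is bounded by the volume of a bounded set on which $\Omega$ lies in an interval of length $C/T$.

Suppose two momenta are fixed. If the free slots have the same direction, then $\Omega=\pm2|\ell-\ell_0|^2+\text{const}$ in the free momentum $\ell$, and the volume is $O(1/T)$. Otherwise they carry $\ell$ and $\ell+q$ with $q$ fixed, and $\Omega=\pm2q\cdot\ell+\text{const}$. The volume is $O(1/(T|q|))$, and (W1) applies.

If one momentum is fixed, then $\Omega=\pm2p\cdot q$. The volume is at most $CT^{-1}\int_{|q|\le C}|q|^{-1}dq$. ∎

**Lemma 3.** *Let $|s|\le T$.*

*(i) In the coordinates (2), put*
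$$
m_s(k)=L^{-2d}\sum_{p,q\in\Lambda}W^2e^{is\Omega}\phi_2(k_2)\phi_3(k_3)\phi_4(k_4).
$$
*Then $\|m_s\|\le C\langle s\rangle^{-d}\prod_j\|\phi_j\|$. The same holds in $\mathcal A_1$. It also holds for all real $s$ if the normalized sum is replaced by an integral.*

*(ii) Let $v,w$ be joined by a double edge with momenta $\ell,\ell'$, and let $s=t_v-t_w$. Put*
$$
J=L^{-d}\sum_\ell W_vW_we^{it_v\Omega_v+it_w\Omega_w}\phi(\ell)\phi'(\ell'),
$$
*a function of the four outer momenta. Fix one outer momentum at $v$ and one at $w$. Summing over the remaining free momentum, we have $L^{-d}\sum|J|\le C\langle s\rangle^{-d/2}\|\phi\|\|\phi'\|$.*

*Proof.* Let $P$ be a fixed nondegenerate quadratic form on $\mathbb R^n$, and let $u$ be smooth and supported in a fixed ball. Uniformly in $y$,
$$
\Big|L^{-n}\sum_{p\in L^{-1}\mathbb Z^n}u(p)e^{isP(p)+iy\cdot p}\Big|\le C\langle s\rangle^{-n/2}\|u\|_{C^{2n}}. \tag{3}
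$$
Indeed, the corresponding integral is $O(\langle s\rangle^{-n/2})$ by the dispersive estimate. It is $O(|y|^{-2n})$ for $|y|\ge CL$ by integration by parts. Poisson summation over $y+2\pi L\mathbb Z^n$ gives (3).

For (i), expand the $\phi_j$ and the factor in (W2) into plane waves, Fourier transform $W_0^2$ in $k$, and apply (3) with $P=2p\cdot q$. The output frequency in $k$ is the sum of the frequencies of the $\phi_j$ and of $W_0^2$. This gives the $\mathcal A_1$ bound as well.

For (ii), expand in plane waves in the same way. The sum $\Omega_v+\Omega_w$ does not depend on $\ell$. If the two edges have the same direction, apply (3) with $P=\pm2|\ell|^2$.

Otherwise $\ell'=\ell+q$, where $q$ parametrizes the free outer momentum. Poisson summation bounds each plane-wave contribution to $|J|$ by $C\Psi(y\pm2sq)$, where $y$ is independent of $q$ and
$$
\Psi(x)=\sum_{n\in2\pi L\mathbb Z^d}\langle x+n\rangle^{-d-1}.
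$$
The function $\Psi$ changes by a bounded factor under bounded shifts, and has bounded integral over balls of radius $CL$. Hence $L^{-d}\sum_{|q|\le C}\Psi(y\pm2sq)\le C\langle s\rangle^{-d}$. ∎

**Lemma 4.** *Let $N\le T$. Let $\theta$ be a function on $[0,t]^N$ that depends only on the order of the coordinates, with $|\theta|\le1$. Fix the coordinates outside a set $S$, and let $\hat\theta(\xi)=\int\theta\,e^{i\xi\cdot\mathbf t_S}d\mathbf t_S$. Tile $\mathbb R^S$ by cubes $\square$ of side $1/T$, and let $R=\sup_{B^4}|\Omega|$. Then*
$$
\sum_{\square\cap[-R,R]^S\ne\emptyset}\ \sup_\square|\hat\theta|\le(CN^2T\log^2T)^{|S|}.
$$

*Proof.* The function $\theta$ is constant on each of at most $N^{|S|}$ products of simplices. It suffices to prove the bound $(CNT\log^2T)^m$ for one simplex $\{u<t_1<\dots<t_m<u'\}$.

Put $\omega_j=\xi_j+\dots+\xi_m$ and $\omega_{m+1}=0$. Up to a phase, the integral is the convolution of the functions $1_{s\ge0}e^{i\omega_js}$, evaluated at $u'-u\le T$. Multiplying by $e^{-s/T}$ and using Fourier inversion, as in [12], bounds it by
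$$
C\int_{\mathbb R}\prod_{j=1}^{m+1}|\omega_j+\alpha+i/T|^{-1}\,d\alpha .
$$
This majorant varies by a factor of at most $(1+m)^m$ within a cube. The required sum is therefore at most $(1+m)^mT^m$ times its integral over $|\omega_j|\le m(R+1)$. The region $|\alpha|\le2m(R+1)$ contributes at most $(C\log T)^{m+1}$ to that integral, and the rest contributes at most $C^m$. ∎

## 3. The diagram bound

A *diagram* $G$ is a connected graph on $N\ge1$ vertices in which all slots but two belong to edges. These two are its *legs*; one is incoming and one is outgoing.

Each edge or leg $e$ has a weight $\phi_e\in\{f_0^{j/2}:j=0,\pm1,\pm2\}$. Only values on $B$ matter, so we extend these weights from $B$ to fixed elements of $\mathcal A$. With momentum $k$ on both legs, put
$$
A_G(\mathbf t,k)=L^{-dN}\sum_{\text{edge momenta}}\ \prod_vW_ve^{it_v\Omega_v}\prod_e\phi_e(k_e).
$$
An *admissible sum of order $N$* is an expression
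$$
\sum_Gc_G\int_{0<t_1<\dots<t_N<t}A_G(\mathbf t,k)\,d\mathbf t,\qquad |c_G|\le C^N,
$$
where $G$ ranges over diagrams on $\{1,\dots,N\}$. Grouping the labellings of each isomorphism class turns it into
$$
\sum_{[G]}\int_{[0,t]^N}\theta_G(\mathbf t)A_G(\mathbf t,k)\,d\mathbf t, \tag{4}
$$
where $|\theta_G|\le C^N$ and $\theta_G$ depends only on the order of the times.

A *melon* is a pair of vertices joined by three edges. To remove it, delete both vertices and join their two outer lines. Distinct melons are disjoint and their removals commute. Removing melons as long as possible therefore gives a unique *reduced diagram* $G'$ and a unique pairing of the removed vertices. We call $G$ *melonic* if $G'$ is a bare line.

**Proposition 5.** *There is an absolute constant $C_1\ge2$ with the following property. Suppose*
$$
\delta_N:=\frac{(N\log T)^{C_1}}{\eta\sqrt T}\le\frac12 .
$$
*Then an admissible sum of order $N$ has modulus at most $(C\sqrt T)^N$, and its non-melonic part has modulus at most $(C\sqrt T)^N\delta_N$.*

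The proof occupies the rest of this section.

### 3.1 Melons

Summing the inner momenta of a melon produces the function $m_s$ of Lemma 3(i). Thus $A_G$ equals $A_{G'}$ with new weights, which depend only on the removed times and satisfy
$$
\prod_e\|\phi_e\|\le C^N\prod_{\text{removed pairs }\{v,w\}}\langle t_v-t_w\rangle^{-d}. \tag{5}
$$
If $G'$ has an edge from a vertex to itself, then $A_G=0$ by (W1). We discard such diagrams.

A melonic diagram consists of a first melon, with a melonic diagram or a bare line on each of its three inner lines and on its outgoing line. These diagrams are therefore counted by quaternary trees. It follows that each $G'$ arises from at most $C^N$ classes of order $N$. By (5), the melonic part of (4) is at most $C^NT^{N/2}$.

### 3.2 Peeling a reduced diagram

Let $G'$ have $N'\ge1$ vertices. It has no loops and no triple edges. It has $2N'-1$ edges, so its cycle rank is $N'$.

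The *core* of a graph is obtained by deleting its legs and bridges, and then its isolated vertices. Start with the core $\Gamma_0$ of $G'$. While the current core is nonempty, select a vertex $v$:

- **(a)** of degree 2, if possible;
- **(b)** otherwise, if possible, of degree 3 and not joined by a double edge to a vertex of degree 3;
- **(c)** otherwise, of degree 3.

Delete $v$ and pass to the core. A choice always exists, since $G'$ is connected and has legs, and so has no 4-regular subgraph. Fix one run of this procedure for each $G'$, and let $r$ be its number of steps of type (a).

**Lemma 6.** *We have $r\ge1$, and there are $(N'+r)/2$ steps. All but at most $16r$ steps are "regular", with the following structure. The step removes exactly two vertices $v,w$, both of degree 3, a double edge between them, and two edges $vx,wy$. The vertices $x,y$ are distinct, are joined by a double edge, and pass from degree 4 to degree 3.*

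*Proof.* Let $\Gamma$ be the component containing the selected vertex $v$. It has no bridges and $\deg v\le3$, so $\Gamma-v$ is connected. The cycle rank therefore drops by $\deg v-1$. This gives the number of steps.

Deleting the bridges of $\Gamma-v$ leaves $j$ nontrivial components and $h$ single vertices. The bridges form a tree on these pieces. Hence the number of edges of $\Gamma$ leaving a piece, summed over the pieces, is
$$
2(j+h-1)+\deg v .
$$
At least two edges leave each piece. This has the following consequences.

- In a step (a), exactly two edges leave each piece. The $h+1$ removed vertices all have degree 2, and the surviving vertices lose $2j$ edge ends.
- In a step (b) or (c), single vertices have degree at least 3. So $h\le1$, and the survivors lose at most $2j+1$ edge ends. Also $j\ge1$, since otherwise $\Gamma$ is a triple edge.

Let $c_0\ge1$ be the number of components of $\Gamma_0$. Each step changes the number of components by $j-1$, and $j=0$ occurs only in steps (a). Therefore
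$$
c_0+\sum_{\text{steps}}(j-1)_+\le r. \tag{6}
$$
In particular $r\ge1$.

For a core, define
$$
\psi=\tfrac12\sum_v(4-\deg v)=\#\text{vertices}-\text{cycle rank}+\#\text{components}.
$$
Initially $0\le\psi\le c_0$, so $\Gamma_0$ has at most $c_0$ vertices of degree 2. A step that creates such a vertex is followed by a step (a). By (6), the number of vertices that ever have degree 2 is at most
$$
c_0+\sum_{\text{(a)}}2j+\sum_{\substack{\text{(b) or (c),}\\ \text{followed by (a)}}}(2j+1)\le7r .
$$
A step (a) changes $\psi$ by $j-h-1$, so these steps together decrease $\psi$ by at most $7r$. Every other step changes $\psi$ by $j-h\ge0$. Since $\psi$ ends at zero, at most $7r$ steps with $\deg v=3$ have $(j,h)\ne(1,1)$.

Suppose $\deg v=3$ and $(j,h)=(1,1)$. The single vertex $w$ has degree 3 and meets one bridge, so it has a double edge to $v$. The step is thus of type (c). In particular there are at most $7r$ steps (b).

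Call such a step *regular* if the next step is also of type (c). The number of other steps is at most $r+7r+(r+7r)=16r$.

After a regular step no vertex has degree 2. So $x\ne y$, and both pass from degree 4 to degree 3. As the next step is of type (c), $x$ then has a double edge to a vertex $x'$ of degree 3. If $x'\ne y$, then $x'$ already had degree 3 before the step. Since that step was of type (c), $x'$ also had a double edge to a vertex of degree 3, necessarily different from $x$. This contradicts $\deg x'=3$. Hence $x'=y$. ∎

**Counting.** At most $31r$ vertices lie outside the pairs $\{v,w\}$ of regular steps. The relation $\{v,w\}\to\{x,y\}$ arranges these pairs into disjoint ladders, because a vertex passes from degree 4 to degree 3 only once.

After the step, $xy$ is the only double edge at $x$ or $y$. So the pair following the last rung of a ladder consists of two of the outside vertices, and there are at most $16r$ ladders.

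The underlying graph is determined by the lengths of the ladders and a matching of the $O(r)$ remaining slots. Slot numberings, weights and melon insertions cost $C^N$. Since $r\le N$,
$$
\#\{\text{classes }[G]\text{ of order }N\text{ with a given }r\}\le C^NN^{C'r}, \tag{7}
$$
with $C'$ an absolute constant.

### 3.3 Amplitudes

Let $S$ be the set of vertices selected in non-regular steps, so $|S|\le16r$. In one term of (4), fix all times outside $S$ and remove the melons. Then perform two operations:

1. Integrate the times in $S$, producing $\hat\theta_G((\Omega_v)_{v\in S})$.
2. Sum the inner momentum of each regular pair, producing a factor $J$ as in Lemma 3(ii).

These operations are independent, since an inner momentum touches only its own pair.

Now take absolute values, and restrict $(\Omega_v)_{v\in S}$ to a cube $\prod_{v\in S}I_v$ of side $1/T$.

The peeling parametrizes the momenta. The momentum on a bridge is determined by conservation, summed over one side of the bridge. Thus $k$ determines all momenta outside $\Gamma_0$. At each step, $\deg v-1$ free momenta at $v$, together with the earlier ones, determine the momenta on all edges removed in that step. The normalization $L^{-dN'}$ supplies one factor $L^{-d}$ for each free momentum.

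Assign the factor $|J|$ to each regular step, and the factor $|W_v|1_{\Omega_v\in I_v}$ to each other step. Bound all remaining factors by their suprema. The factor of a step does not depend on the momenta of later steps, so we can sum from the last step to the first. Lemmas 2 and 3 and (5) give
$$
\sup_\square|\hat\theta_G|\cdot C^N\eta^{-r}T^{-|S|}\prod_{\text{melons and regular pairs}}\langle t_v-t_w\rangle^{-d/2}.
$$

Sum over cubes by Lemma 4, and integrate the times outside $S$. The pairs are disjoint and $d/2>1$, so one time in each pair costs $O(1)$. The number of times that cost $T$ is
$$
N-\frac{N-N'}2-\frac{N'+r}2=\frac{N-r}2 .
$$
Therefore
$$
\Big|\int\theta_GA_G\,d\mathbf t\Big|\le(C\sqrt T)^N\Big(\frac{(N\log T)^{32}}{\eta\sqrt T}\Big)^r .
$$
Multiplying by (7) and summing over $r\ge1$ proves Proposition 5. ∎

## 4. Control of the quantum evolution

From now on $T=\tau_0\lambda^{-2}$ and $M=\lceil C_2\log L\rceil$. The constants are chosen in this order.

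1. Take $\tau_0\le1$ so small that $C\lambda\sqrt T=C\sqrt{\tau_0}\le\frac12$ in each of the finitely many geometric series below.
2. Take $C_2$ large.
3. Take $\epsilon<(1-\kappa)/C_1$. Then $\delta_{2M}\le\frac12$ for small $\lambda$.

In expansions in $\lambda$, the kernel $W$ is held fixed.

The modes outside $B$ form a stationary tensor factor, and $f=f_0$ there. We omit them, leaving $O(L^d)$ modes. Put $\tilde\rho_t=e^{itH_0}\rho_te^{-itH_0}$ and $V_t=e^{itH_0}Ve^{-itH_0}$.

### 4.1 Coherent states

Let $|z\rangle$ be the normalized coherent state with $a_k|z\rangle=z_k|z\rangle$, and put $F_O(z)=\langle z|O|z\rangle$. Write $\partial_k=\partial/\partial z_k$ and $\bar\partial_k=\partial/\partial\bar z_k$.

Multiplying $O$ on the left by $a_k^*$ or $a_k$ acts on $F_O$ as $\bar z_k$ or $z_k+\bar\partial_k$. Multiplying on the right acts as $\bar z_k+\partial_k$ or $z_k$. Hence $F_{i[V_t,O]}=\mathcal L_tF_O$, where, writing $j$ for $k_j$,
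$$
\mathcal L_t=\frac i{2L^d}\sum We^{it\Omega}\Big[\bar z_1\bar z_2\big(2z_3\bar\partial_4+\bar\partial_3\bar\partial_4\big)-z_3z_4\big(2\bar z_1\partial_2+\partial_1\partial_2\big)\Big]. \tag{8}
$$
Each of its four terms is a vertex with one or two *derivative slots*. The others are *multiplication slots*.

We need the following bound:
$$
\text{every first or second partial derivative of }F_O\text{ is bounded by }2\|O\|. \tag{9}
$$
Conjugating $O$ by a Weyl operator reduces this to $z=0$. There it follows by expanding $|z\rangle=e^{-|z|^2/2}e^{\sum z_ka_k^*}|0\rangle$ to second order.

Use indices $\alpha=(k,\pm)$, with $\bar\alpha=(k,\mp)$. Introduce coordinates $x^{(k,+)}=z_k/\sqrt{f_0(k)}$ and $x^{\bar\alpha}=\overline{x^\alpha}$. With $\partial_\alpha=\partial/\partial x^\alpha$ and summation over repeated indices,
$$
\mathcal L_t=b_t^\alpha(x)\partial_\alpha+c_t^{\alpha\beta}(x)\partial_\alpha\partial_\beta ,
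$$
where $b$ is cubic and $c$ is quadratic. Complex conjugation bars all indices.

Let $g$ be a standard complex Gaussian vector, with $\mathbb Eg^\alpha g^\beta=\delta_{\alpha\bar\beta}$. Then $\rho_0$ is the average of $|z\rangle\langle z|$ over $x=g$ [10]. Gaussian integration by parts reads
$$
\mathbb E[u\,\partial_\gamma F]=\mathbb E[(\partial_\gamma^*u)F],\qquad \partial_\gamma^*=g^{\bar\gamma}-\partial_\gamma .
$$

### 4.2 A polynomial transport

The second-order part of $\mathcal L_t$ is indefinite, so it generates no diffusion. We turn it into a velocity field by integrating by parts.

Define formal series $Z=\sum\lambda^nZ_n(t,g)$ and $K=\sum\lambda^nK_n(t,g)$ by
$$
\partial_tZ^\alpha=\lambda b_t^\alpha(Z)+\lambda\,\partial_\gamma^*\big(c_t^{\alpha\beta}(Z)K_\beta^\gamma\big),\qquad Z|_{t=0}=g,\qquad K=\sum_{j\ge0}(I-DZ)^j, \tag{10}
$$
where $(DZ)^\alpha_\gamma=\partial_\gamma Z^\alpha$. This is a recursion with $Z_0=g$ and $K_0=I$. The coefficients $Z_n$ and $K_n$ are polynomials in $g$ of degrees at most $2n+1$ and $2n$, and $Z_n^{\bar\alpha}=\overline{Z_n^\alpha}$.

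**Lemma 7.** *For $n\le M$ and $t\le T$, every component of $Z_n$ and $K_n$ has $L^2$ norm at most $(C\sqrt T)^n$.*

*Proof.* We show that $\mathbb E|Z_n^\alpha|^2$ and $\sum_\beta\mathbb E|(K_n)^\gamma_\beta|^2$ are admissible sums of order $2n$.

Expand (10) completely. For $n\ge1$, each term of $Z_n^\alpha$ is a *block*: a connected graph on $n$ vertices with a *root* slot, carrying $\alpha$, at its latest vertex. Its other free slots are *leaves*, each carrying a factor of $g$. A block with latest vertex $v$ is built as follows.

1. Choose one of the four terms of (8). Its first derivative slot is the root.
2. Each multiplication slot becomes a leaf or is joined to the root of an earlier block.
3. If there is a second derivative slot, the factor $K$ attaches a chain of $j_v\ge0$ further earlier blocks. The slot is joined to a leaf of the first, and the root of each block is joined to a leaf of the next. The loose end is the last root, or the slot itself if $j_v=0$.
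4. By the two terms of $\partial^*_\gamma$, this loose end either becomes a leaf or is joined to an existing leaf.

Every edge joins an outgoing slot to an incoming slot. Each slot carries a factor $f_0^{\pm1/2}$. Numerical coefficients have modulus at most one.

In $\mathbb E|Z_n^\alpha|^2$, Wick's theorem pairs the leaves of two blocks. Each block has an odd number of leaves, so the result is connected. It is a diagram whose legs are the two roots. Split the time integral into total orders, and label the vertices in increasing time.

It remains to bound the number of terms that give the same labelled diagram. Record at each vertex the choice in item 1, the binary alternatives in items 2 and 4, and the number $j_v$. Each block is absorbed at most once, so $\sum_vj_v\le2n$. There are thus at most $C^n$ records.

The diagram and the record determine the term. To see this, process the vertices in increasing time, keeping track of the blocks already formed. At $v$, the edges at the recorded multiplication slots identify the blocks of item 2. Following the edge at the second derivative slot, and then the edges at successive roots, identifies the $j_v$ blocks of item 3 and the leaves used. The edge at the loose end settles item 4. Edges unused at the end are the Wick pairings. Hence $|c_G|\le C^n$.

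For $K_n$, two chains are joined by the edge carrying $\beta$, and their last roots are the legs. The same reconstruction works once this edge is specified, which costs a factor of at most $4n$. Proposition 5 completes the proof. ∎

### 4.3 The remainder

From now on, $Z$ and $K$ denote the series truncated at order $M$. Let $\sigma_t$ be the average of $|z\rangle\langle z|$ over $x=Z(t,g)$. It is a density matrix, and $\sigma_0=\rho_0$. Define the Dyson coefficients
$$
d_N(t,k)=\int_{0<t_1<\dots<t_N<t}\mathbb E\big[(\mathcal L_{t_1}\cdots\mathcal L_{t_N}|z_k|^2)\big|_{x=g}\big]\,d\mathbf t,\qquad d_0=f_0(k).
$$

**Proposition 8.** *For $t\le T$, we have $\|\tilde\rho_t-\sigma_t\|_1\le L^{-4d}$ and*
$$
\operatorname{tr}(n_k\rho_t)=\operatorname{tr}(n_k\sigma_t)+O(L^{-d})=\sum_{N\le M}\lambda^Nd_N(t,k)+O(L^{-d}).
$$

*Proof.* Define the residuals
$$
R_1^\alpha=\partial_tZ^\alpha-\lambda b_t^\alpha(Z)-\lambda\partial_\gamma^*\big(c_t^{\alpha\beta}(Z)K^\gamma_\beta\big),\qquad
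R_2^{\alpha\nu}=\lambda c_t^{\alpha\beta}(Z)\,(DZ\,K-I)^\nu_\beta .
$$
Let $F$ be smooth with polynomially bounded derivatives. The chain rule and one integration by parts give the exact identity
$$
\frac d{dt}\mathbb EF(Z)=\lambda\,\mathbb E(\mathcal L_tF)(Z)+\mathbb E\big[R_1^\alpha(\partial_\alpha F)(Z)+R_2^{\alpha\nu}(\partial_\alpha\partial_\nu F)(Z)\big]. \tag{11}
$$

By (10), both residuals are polynomials in $\lambda$ divisible by $\lambda^{M+1}$. A Gaussian polynomial $P$ of degree at most $m$ satisfies $\|P\|_6\le C^m\|P\|_2$ by hypercontractivity [13, Ch. 5]. Also $\|\partial_\gamma P\|_2$ and $\|\partial_\gamma^*P\|_2$ are at most $\sqrt{m+1}\,\|P\|_2$.

The coefficient of $\lambda^{n+1}$ in either residual is a sum of at most $(n+1)^2L^C$ terms. Each has a bounded coefficient, at most four factors $Z_{n_i}$ or $K_{n_i}$ with $\sum n_i=n$, and at most one $\partial$ or $\partial^*$. Lemma 7 and Hölder's inequality give
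$$
\sum_\alpha\|R_1^\alpha\|_1+\sum_{\alpha,\nu}\|R_2^{\alpha\nu}\|_1\le L^C\sum_{n\ge M}(C\sqrt{\tau_0})^n\le 2L^C2^{-M}. \tag{12}
$$

Let $\|O\|\le1$, with $O$ supported on finitely many particle-number sectors. Let $U(t,s)$ be the propagator of $\lambda V_t$, and let $F_s$ be the symbol of $U(t,s)^*OU(t,s)$. The sectors are finite dimensional and invariant, so $F_s$ is a Schwartz function and $\partial_sF_s=-\lambda\mathcal L_sF_s$.

By unitarity, (9) holds for $F_s$ uniformly in $s$. The main terms in (11) cancel, and (12) gives
$$
|\operatorname{tr}O(\sigma_t-\tilde\rho_t)|=\Big|\int_0^t\frac d{ds}\mathbb EF_s(Z(s))\,ds\Big|\le CTL^C2^{-M}\le L^{-4d}
$$
for $C_2$ large. Taking the supremum over $O$ proves the trace-norm bound.

Conservation of particle number gives $\operatorname{tr}(n_k^2\tilde\rho_t)\le CL^{2d}$. Lemma 7 and hypercontractivity give $\operatorname{tr}(n_k^2\sigma_t)\le C$. Applying Cauchy–Schwarz to the two distributions of $n_k$,
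$$
|\operatorname{tr}n_k(\tilde\rho_t-\sigma_t)|\le CL^d\|\tilde\rho_t-\sigma_t\|_1^{1/2}\le CL^{-d}.
$$

Finally, $\operatorname{tr}(n_k\sigma_t)=f_0(k)\,\mathbb E|Z^{(k,+)}|^2$ is a polynomial in $\lambda$. Iterating (11) on polynomials $F$, modulo $\lambda^{M+1}$, shows that its coefficients up to order $M$ are the $d_N$. By Lemma 7, its higher terms sum to $O(M2^{-M})$. ∎

## 5. Proof of Theorem 1(i)

Expand $d_N$ using (8) and Wick's theorem. Each derivative slot acts on a multiplication slot of a later vertex, or on one of the two factors of $|z_k|^2$. These two factors serve as legs. The remaining factors are paired by *Wick edges* of weight $f_0$.

Every vertex is connected to a leg, and each component has equally many incoming and outgoing legs. So the graph is connected. A term is determined by its diagram and the choices among the four terms of (8). Thus $d_N$ is an admissible sum, and by Proposition 5 the non-melonic terms contribute at most
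$$
\sum_{N\le M}2^{-N}\delta_N\le C\lambda^{1-\kappa}|\log\lambda|^C. \tag{13}
$$

**Second order.** Let $\mathbb E_f$ denote Gaussian expectation with $\mathbb E_f|z_k|^2=f(k)$, and let $\langle\cdot\rangle_f$ be the corresponding quasifree state. Contractions within one vertex vanish by (W1). Wick's theorem therefore gives
$$
-\big\langle[V_t,[V_{t+s},n_k]]\big\rangle_f=L^{-2d}\sum W^2e^{is\Omega}\,\mathcal G(f)\,(\delta_{k_1k}+\delta_{k_2k}-\delta_{k_3k}-\delta_{k_4k}).
$$
By the symmetries of $W$, this says
$$
\mathbb E_f\big[\mathcal L_t\mathcal L_{t+s}|z_k|^2\big]=\mathcal Q_s(f)(k):=4L^{-2d}\sum_{p,q\in\Lambda}W^2\cos(s\Omega)\,\mathcal G(f). \tag{14}
$$

By Lemma 3(i), $\mathcal Q_s$ is a cubic polynomial on $\mathcal A$ with coefficients of norm $O(\langle s\rangle^{-d})$. For a polynomial map $\Phi$ on $\mathcal A$, put $\mathcal D_s\Phi(f)=\Phi'(f)[\mathcal Q_s(f)]$. After $j$ applications to the identity map, each term has at most $2j+1$ factors $f$. Hence
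$$
\|\mathcal D_{s_1}\cdots\mathcal D_{s_m}\mathrm{id}(f_0)\|\le C^mm!\prod_j\langle s_j\rangle^{-d}. \tag{15}
$$

**Melonic terms.** Let $N=2m$. Call a melonic term *consecutive* if its pairing is $\{1,2\},\{3,4\},\dots$.

In any other melonic term, some third time lies between the two times of a pair. Since $\int|s|\langle s\rangle^{-d}ds<\infty$, formulas (4) and (5) bound the sum of those terms by $C^mT^{m-1}$.

In a consecutive term, vertices 1 and 2 are joined directly by three edges. Otherwise one of their three lines would contain a nonempty subdiagram attached only to 1 and 2. Its latest vertex would have no later vertex or leg on which to act with its derivative slot.

The two outer edges of this earliest melon end on multiplication slots or legs. Replacing the melon by a Wick edge gives a consecutive term of order $N-2$. Conversely, each consecutive term of order $N$ arises exactly once by inserting a term of (14) into a Wick edge of a consecutive term of order $N-2$.

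Summing over these insertions applies $\mathcal D_{t_2-t_1}$. By induction, with $s_j=t_{2j}-t_{2j-1}$, the consecutive terms sum to
$$
\int_{[0,T]^m}\frac{(t-\sum_js_j)_+^m}{m!}\,\mathcal D_{s_1}\cdots\mathcal D_{s_m}\mathrm{id}(f_0)(k)\,d\mathbf s .
$$
By (15), replacing the numerator by $t^m$ costs at most $C^mT^{m-1}$.

Put $\mathcal D=\int_0^T\mathcal D_s\,ds$. For $\tau\le\tau_0$, the series
$$
f^L(\tau)=\sum_{m\ge0}\frac{\tau^m}{m!}\mathcal D^m\mathrm{id}(f_0)
$$
converges geometrically in $\mathcal A$. It is the Taylor series of the solution of $\partial_\tau f^L=\int_0^T\mathcal Q_s(f^L)\,ds$ with datum $f_0$. Together with Proposition 8 and (13), this gives
$$
\big|\operatorname{tr}(n_k\rho_{\tau/\lambda^2})-f^L(\tau,k)\big|\le C\lambda^{1-\kappa}|\log\lambda|^C. \tag{16}
$$

**The continuum limit.** Define $\mathcal Q_s^\infty$ by replacing the normalized sum in (14) by an integral, and put $Q^W=\int_0^\infty\mathcal Q_s^\infty\,ds$.

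The map $(p,q)\mapsto2p\cdot q$ sends continuous compactly supported densities to continuous densities. Fourier inversion at zero, justified by Lemma 3(i), shows that $Q^W$ is the operator in (1) with $W$ in place of $W_0$. By the same lemma, the solution $f^W$ of $\partial_\tau f^W=Q^W(f^W)$ with datum $f_0$ is uniformly bounded in $\mathcal A_1$ for $\tau\le\tau_0$, if $\tau_0$ is small.

For a plane wave of frequency $y$ in the proof of Lemma 3(i), the Riemann sum differs from the integral by $O((\langle s\rangle+|y|)/L)$. Using (W2), we obtain for $s\le T$
$$
\|\mathcal Q_s(f^W)-\mathcal Q_s^\infty(f^W)\|\le C\min\Big(\frac{\langle s\rangle}{L\eta},\langle s\rangle^{-3}\Big).
$$
Integration in $s$ and Gronwall's inequality give
$$
\|f^L-f^W\|\le C(L\eta)^{-1/2}+CT^{-2}\le C\lambda^{1-\kappa}.
$$

In case (A), $f^W=f$. In case (B), on bounded subsets of $C_b$,
$$
\|Q^W(u)-Q(u)\|_\infty\le C\int e^{-|p|^2/\eta^2}\frac{dp}{|p|}\le C\eta^{d-1}.
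$$
Gronwall's inequality gives $\|f^W-f\|_\infty\le C\eta^{d-1}$. With (16), this proves (i). ∎

## 6. Proof of Theorem 1(ii)

The modes outside $B$ contribute the required Gaussian factor directly. For the others, put $t=\tau\lambda^{-2}$ and
$$
Y=\sum_{n\le M}\lambda^nY_n,\qquad Y_n=L^{-d/2}\sum_{k\in\Lambda\cap B}\overline{\phi(k)}\,e^{-it|k|^2}\sqrt{f_0(k)}\,Z_n^{(k,+)} .
$$
By Proposition 8, their contribution to the Weyl expectation is
$$
\exp\Big(-\tfrac12\int_B|\phi|^2\Big)\,\mathbb Ee^{2i\operatorname{Re}Y}+o(1).
$$

Momentum conservation and the orientation of edges give $\mathbb EZ_n^\alpha=0$, and $\mathbb EZ_n^\alpha Z_{n'}^\beta=0$ unless $\beta=\bar\alpha$. Thus $\mathbb EY=\mathbb EY^2=0$. By part (i) and Proposition 8, $\mathbb E|Y|^2\to\int_Bf(\tau)|\phi|^2$. By Lemma 7, $\|\lambda^nY_n\|_2\le C2^{-n}$.

It therefore suffices to show that each fixed truncation of $Y$ is asymptotically Gaussian. By the method of moments, this follows if every fixed joint cumulant of at least three of the variables $\lambda^nY_n$, $\lambda^n\overline{Y_n}$ tends to zero.

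Such a cumulant is the sum over Wick pairings that connect all the factors. It vanishes unless its order is $2m\ge4$ and its total number of vertices is $N\ge1$. It is then a finite sum over connected loopless graphs with $2m$ legs and bounded weights. The prefactor is $\lambda^NL^{-d(N+m)}$, and the leg momenta are also summed.

Join all legs to a new vertex $*$. Fix the momentum on one leg and delete that edge; its normalized sum costs $O(1)$. The remaining graph has cycle rank $N+m-1$.

Peel its core, always selecting a vertex other than $*$ of degree 2 or 3. Such a vertex exists in every nonempty core. Otherwise, by connectedness of the original graph, the core would contain every original vertex with all four edges, including the deleted one.

If $r$ selected vertices have degree 2, then the set $S$ of all selected vertices has size $(N+m-1+r)/2$. Apply the argument of Section 3.3 with this $S$ and with no melons or regular pairs. It uses only Lemmas 2 and 4, and bounds the contribution of the graph by
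$$
C_{N,m}\,\lambda^N(\log T)^{2N}\eta^{-r}T^{N-|S|}\le C_{N,m}(\log T)^{2N}\,T^{-(m-1)/2}(\eta\sqrt T)^{-r}.
$$
This tends to zero because $m\ge2$ and $\eta\sqrt T\ge1$. ∎
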